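\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
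\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Localization Principle for Real Reductive Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a real reductive group acting on a smooth affine variety, we study the homology of the Schwartz space as a module over the ring of invariants. We prove that its Hausdorff quotient is detected, in every degree, on infinitesimal neighborhoods of one fixed order of the fibers of the quotient map. In degree zero this gives Bernstein's localization principle for such actions: the equivariant distributions supported on fibers span a dense subspace of all equivariant distributions. We also determine the closed span of the regular orbital integrals, and deduce that they are dense whenever the corresponding quantum Hamiltonian reduction is a simple algebra.
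\end{abstract}

\tableofcontents

\section{Introduction}

A basic way to study functions on the source of a map is to work one fiber at a time. For a Nash submersion, Aizenbud and Carmeli \cite{AC} showed that the Schwartz sections of the relative de Rham complex are governed by the homology of the fibers. Their work grew out of questions about Nash stacks, where the central example is the map from the quotient stack $[X/G]$ of a reductive action to the categorical quotient. The role of the de Rham complex is then played by the complex computing the homology of $G$ with coefficients in $\Sc(X)$. The fibers are singular and may contain infinitely many orbits, and it is no longer clear that they see this homology.

In degree zero, and over a non-Archimedean field, they do. This is Bernstein's localization principle \cite[\S1.4]{Be84}: every equivariant distribution is a limit of sums of equivariant distributions supported on single fibers. Its proof rests on the fact that test functions are locally constant. Over $\RR$, what has been available for reductive actions is one consequence of it: if no fiber supports a non-zero equivariant distribution, then there are none at all \cite[Theorem 4.0.1]{AG09}. This says nothing about the equivariant distributions when they do exist.

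In this paper we prove the principle itself, for every action of a real reductive group on a smooth affine variety, and in every homological degree.

\subsection{Main Results}

Let $\bG$ be a reductive algebraic group over $\RR$, not necessarily connected, acting on a smooth affine variety $\bX$. Let $\pi\colon\bX\to\bY=\Spec\RR[\bX]^{\bG}$ be the quotient map. We write $G,X,Y$ for the sets of real points, and $\fm_y\subset\RR[\bY]$ for the maximal ideal of $y\in Y$. Actions over $\CC$ are included by restriction of scalars.

Let $E$ be the tensor product of a finite-dimensional complex algebraic representation of $\bG$ with a continuous character of $G$. We denote by
\[
H_i(X):=H_i(G;\Sc(X)\otimes E)
\]
the Schwartz homology \cite{CS} of the space of $E$-valued Schwartz functions. It is a locally convex space and a module over $\RR[\bY]$. The continuous dual of $H_0(X)$ is the space $(\Sc^*(X)\otimes E^*)^G$ of equivariant tempered distributions. Dual spaces always carry the weak topology.

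\begin{introthm}[Main Theorem]\label{A}
There is an integer $N$ such that, for every $i$,
\[
\bigcap_{y\in Y}\overline{\fm_y^N\,H_i(X)}=\overline{\{0\}}.
\]
Equivalently, the continuous functionals on $H_i(X)$ that are annihilated by $\fm_y^N$ for some $y\in Y$ span a dense subspace of $H_i(X)^*$.
\end{introthm}

There is no assumption on the stabilizers or on the number of orbits in a fiber. Unlike in the non-Archimedean case, one cannot always take $N=1$ (Example \ref{ex:N}). The theorem concerns the Hausdorff quotient of $H_i(X)$; we neither use nor prove that $H_i(X)$ itself is Hausdorff.

The first consequence is the principle in Bernstein's original form.

\begin{introcor}[Localization Principle]\label{B}
Let $\phi\colon X\to T$ be a continuous $G$-invariant map to a Hausdorff space. The equivariant tempered distributions that are supported on a single fiber of $\phi$ span a dense subspace of $(\Sc^*(X)\otimes E^*)^G$. They also span a dense subspace of the space of all equivariant distributions, tempered or not.
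\end{introcor}

The second consequence concerns orbital integrals. Assume that $\bG$ is connected and that $E=\chi$ is a character. We call $\Delta\in\RR[\bY]$ a \emph{discriminant} if every $x\in X$ with $\Delta(x)\neq0$ has a closed orbit and its stabilizer acts trivially on the normal space to this orbit. A non-zero discriminant exists whenever the generic orbits are closed. The \emph{regular orbital integrals} are the functionals
\[
f\mapsto\int_{G/G_x}f(gx)\chi(g)^{-1}\,dg,\qquad \Delta(x)\ne0,\quad \chi|_{G_x}=1.
\]
Let $D(\bX)$ be the algebra of complex algebraic differential operators on $\bX$, let $\fg_\chi\subset D(\bX)$ be the space of operators by which $\fg$ acts on $\Sc(X)\otimes\chi$, and let
\[
\cA_\chi:=\bigl(D(\bX)/\fg_\chi D(\bX)\bigr)^{\bG}
\]
be the quantum Hamiltonian reduction.

\begin{introcor}\label{C}
Let $\Delta$ be a discriminant and let $N$ be as in Theorem \ref{A}.
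\begin{enumerate}
\item The closed span of the regular orbital integrals is the closure of $\Delta^N\cdot H_0(X)^*$.
\item If $\cA_\chi$ is simple and there is at least one regular orbital integral, then the regular orbital integrals span a dense subspace of the equivariant tempered distributions.
\end{enumerate}
\end{introcor}

The simplicity of $\cA_\chi$ depends only on the complexified action and on $d\chi$. It holds, for instance, for $\mathrm{GL}_n$ acting on $\mathfrak{gl}_{n+k}$, for all $n,k\ge1$ and all unitary characters (Example \ref{ex:gl}).

\subsection{Related Work}

The closest earlier result is the vanishing theorem mentioned above, due to Aizenbud, Gourevitch and Sayag \cite[Appendix D]{AG09}. Corollary \ref{B} contains it for affine varieties, which is the essential case. Our reduction to linear actions follows the generalized Harish-Chandra descent of \cite{AG09}. Theorem \ref{A} can also be viewed as an equivariant analog of Whitney's spectral theorem \cite{Wh}. That theorem does not apply here, since it concerns modules of finite rank.

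Schwartz homology was studied in \cite{AGKL,CS}, and for Nash stacks in \cite{Sa}. The description by fibers in \cite{AC} is finer than ours, as it identifies a homotopy type, but it is restricted to submersions of manifolds.

The density of orbital integrals is classical for the adjoint action, see \cite{Bo}. For $p$-adic symmetric spaces it was investigated by Rader and Rallis \cite{RR}. The idea of using the simplicity of an algebra of invariant differential operators to control invariant distributions is taken from Levasseur and Stafford \cite{LS}, who use it to exclude eigendistributions supported on the singular set.

Several of our tools are adapted from other settings. The estimate of Section \ref{sec:ell} is a positive commutator estimate with a weight, of the kind used at radial points in \cite{Me} and for hyperbolic flows in \cite{FS}. We combine it with H\"ormander's Hilbert space method \cite{Ho}, and the outcome resembles Atiyah's transversal ellipticity \cite{At}, although our actions are not proper. Section \ref{sec:cont} uses Bernstein's method of analytic continuation \cite{Be72}, which was applied to holonomic equivariant distributions in \cite{GSS}. Related finite length results for bimodules over Hamiltonian reductions appear in \cite{Lo1}.

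\subsection{Outline of the Proof}

\subsubsection{Reduction to the Null Cone}
By Luna's slice theorem and induction on the group, we may assume that $X$ is a representation $W$ and that the theorem holds away from the null cone $\pi^{-1}(0)$. The null cone is the zero set of an invariant polynomial $\rho\ge0$. For an equivariant distribution $u$ and $\re\lambda\gg0$, the product $\rho^\lambda u$ is a limit of equivariant distributions supported away from the null cone.

Suppose that $\rho^\lambda u$ continues meromorphically to $\lambda=0$. Then its constant term is again such a limit, and it differs from $u$ by an equivariant distribution supported on the null cone. This would finish the proof. However, a general equivariant distribution is not holonomic, and need not have such a continuation. The main task is to find a dense set of equivariant distributions that do.

\subsubsection{Smooth Equivariant Distributions}
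Equivariant distributions usually cannot be approximated by equivariant smooth functions. Instead, we regard $u$ as smooth if applying \emph{invariant} differential operators to it, up to a given degree, does not take it out of one fixed Sobolev space. We prove that such distributions are dense (Theorem \ref{thm:smooth}).

To construct them, we choose an invariant polynomial $P$ on the phase space $W\oplus W^*$ which is positive on the non-zero minimal vectors of Kempf and Ness. Its quantization $\hat P$ is in general far from elliptic. But at a vector that is not minimal, the group moves the length to first order, and a large power of the length, used as a weight, turns the equivariance equations into an estimate. As a result, $\hat P$ behaves on equivariant distributions like an elliptic operator, and its resolvent provides the required smoothing.

\subsubsection{Analytic Continuation}
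Finally, we prove a functional equation of the form
\[
\rho^\lambda=\sum_\nu c_\nu(\lambda)\,a_\nu\,\rho^{\lambda+M}a'_\nu
\]
modulo the action of $\fg$, in which the differential operators $a_\nu,a_\nu'$ are invariant (Proposition \ref{prop:fe}). This is an identity of operators, so it does not depend on $u$. If $u$ is smooth, then the orders of the distributions $a'_\nu u$ are bounded independently of $M$. Taking $M$ larger than this bound gives the continuation.

\section{Descent}\label{sec:descent}

In this section we show that Theorem \ref{A} is local on $Y$ and depends only on the slice representations.

\subsection{Schwartz Homology}

We refer to \cite{AG08} for Schwartz functions on Nash manifolds. Fix a maximal compact subgroup $K\subset G$ and a Cartan decomposition $\fg=\fk\oplus\fp$. We use two results of \cite[\S7]{CS}. First, $H_\bullet(X)$ is the homology of the relative Lie algebra complex
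\[
\bigl({\textstyle\bigwedge^\bullet}\fp\otimes\Sc(X)\otimes E\bigr)_K,
\]
with the subquotient topology. Second, Shapiro's lemma holds. We need it in the following form: for a reductive subgroup $\bH\subset\bG$ and a representation $V$ of $\bH$, there is a topological isomorphism
\begin{equation}\label{eq:shapiro}
H_\bullet\bigl(G;\Sc(G\times_HV)\otimes E\bigr)\simeq H_\bullet\bigl(H;\Sc(V)\otimes E\bigr).
\end{equation}
Indeed, both groups are unimodular, and the representation on the left is the Schwartz induction of the one on the right. Since \eqref{eq:shapiro} is natural in the inducing representation, it commutes with multiplication by invariant polynomials.

\begin{defn}
Let $I(X)$ be the continuous dual of $\bigoplus_iH_i(X)$. Let $I_N(X)\subseteq I(X)$ be the closed span of the functionals annihilated by $\fm_y^N$ for some $y\in Y$. We say that $X$ is \emph{$N$-localizable} if $I_N(X)=I(X)$.
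\end{defn}

By the Hahn--Banach theorem, $X$ is $N$-localizable if and only if every cycle annihilated by $I_N(X)$ is a limit of boundaries. This is also equivalent to either statement in Theorem \ref{A}.

\begin{lem}\label{lem:trivial}
Let $W=W_0\oplus W'$ be a representation of $\bG$, with trivial action on $W_0$. If $W'$ is $N$-localizable, then so is $W$.
\end{lem}

\begin{proof}
A cycle $f$ for $W$ is a Schwartz function on $W_0$ with values in the cycles for $W'$. If $u\in I(W')$ is annihilated by $\fm_y^N$ and $w\in W_0$, then $f\mapsto u(f(w))$ is an element of $I(W)$ annihilated by $\fm_{(w,y)}^N$. Hence a cycle annihilated by $I_N(W)$ takes values in the closure $\overline B$ of the space $B$ of boundaries for $W'$. The space $\Sc(W_0)\otimes B$ consists of boundaries and is dense in $\Sc(W_0;\overline B)$.
\end{proof}

\subsection{Minimal Vectors}\label{ss:min}

Every real algebraic representation $W$ of $\bG$ has an inner product for which $K$ acts by orthogonal operators and $\fp$ by symmetric operators. We always fix one, and set
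\[
\cM(W):=\{w\in W:\langle Zw,w\rangle=0\text{ for all }Z\in\fp\}.
\]

\begin{thm}[\cite{KN}, see also \cite{RS}]\label{thm:KN}
The $\bG$-orbit of every vector in $\cM(W)$ is Zariski closed. In particular, $\cM(W)$ meets the null cone only at $0$.
\end{thm}

By homogeneity, it follows that $\pi$ is proper on $\cM(W)$. Moreover, the closure of every $G$-orbit meets $\cM(W)$, namely in any of its shortest vectors. Thus $0$ lies in the closure of every $G$-orbit in the null cone. Embedding $\bX$ as a closed invariant subvariety of a representation, we also see that $\pi(X)$ is closed in $Y$, and that the closed $\bG$-orbit over each $y\in\pi(X)$ has a real point.

\subsection{Slices}

Embed $Y$ in $\RR^r$ using generators of $\RR[\bY]$. For an open semi-algebraic set $\Omega\subseteq Y$, put $X_\Omega:=\pi^{-1}(\Omega)\subseteq X$. A \emph{cutoff on $\Omega$} is a function on $Y$, with compact support contained in $\Omega$, which extends to a smooth function on $\RR^r$. A cutoff $\varphi$ acts, through multiplication by $\varphi\circ\pi$, as a continuous $G$-map $\Sc(X)\to\Sc(X_\Omega)\subseteq\Sc(X)$. In particular, it acts on $I(X)$.

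\begin{defn}
We say that $X$ is \emph{$N$-localizable at $y\in Y$} if $y$ has a neighborhood $\Omega$ such that $\varphi I(X)\subseteq I_N(X)$ for every cutoff $\varphi$ on $\Omega$.
\end{defn}

\begin{lem}\label{lem:local}
Let $\varphi$ be a cutoff on $Y$. If $X$ is $N$-localizable at every point of $\supp\varphi\cap\pi(X)$, then $\varphi I(X)\subseteq I_N(X)$. If $X$ is $N$-localizable at every point of $\pi(X)$, then it is $N$-localizable.
\end{lem}

\begin{proof}
The first claim follows from a partition of unity on the compact set $\supp\varphi\cap\pi(X)$. For the second, choose $\psi\in C_c^\infty(\RR^r)$ equal to $1$ near $0$. Then $\psi(\pi/R)f\to f$ in $\Sc(X)$ as $R\to\infty$, so every $u\in I(X)$ is a limit of cutoffs of $u$.
\end{proof}

Recall that an equivariant morphism $\bX'\to\bX$ of affine varieties is \emph{strongly \'etale} if the induced morphism $\bY'\to\bY$ is \'etale and $\bX'\simeq\bX\times_{\bY}\bY'$.

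\begin{lem}\label{lem:etale}
Let $\bX'\to\bX$ be strongly \'etale, and let $y'\in Y'$ have image $y\in Y$. Then $X$ is $N$-localizable at $y$ if and only if $X'$ is $N$-localizable at $y'$.
\end{lem}

\begin{proof}
By the implicit function theorem, there are arbitrarily small neighborhoods $\Omega'\ni y'$ and $\Omega\ni y$ such that $\Omega'\to\Omega$ is bijective and its inverse is the restriction of a Nash map. We identify them, together with their cutoffs. The map $X'_{\Omega}\to X_\Omega$ is a Nash diffeomorphism. Hence a cutoff $\psi$ on $\Omega$ gives $G$-maps between $\Sc(X)$ and $\Sc(X')$ in both directions, and by transposition continuous maps
\[
j_\psi\colon I(X)\to I(X'),\qquad j'_\psi\colon I(X')\to I(X).
\]

We claim that these maps preserve $I_N$. Let $u\in I(X)$ be annihilated by $\fm_z^N$. The maximal ideal $\mathfrak n_z$ of the ring of smooth germs on $Y$ at $z$ is generated by $\fm_z$. So a cutoff whose germ lies in $\mathfrak n_z^N$ is a sum of products of elements of $\fm_z^N$ with cutoffs, and it annihilates $u$. Now for $q\in\RR[\bY']$ we have $q\,j_\psi u=j_{\psi_1}(q\psi\cdot u)$, where $\psi_1$ is a cutoff on $\Omega$ equal to $1$ on $\supp\psi$. It follows that $j_\psi u=0$ if $z\notin\Omega$, and that otherwise $j_\psi u$ is annihilated by $\fm_{z'}^N$, where $z'\in\Omega'$ lies over $z$. The same argument applies to $j'_\psi$.

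Finally, if $\psi=1$ on $\supp\varphi$, then $\varphi u=j'_\psi(\varphi\, j_\psi u)$, and similarly with $X$ and $X'$ interchanged. This gives both implications.
\end{proof}

For $x\in X$ with closed $\bG$-orbit, the stabilizer $\bG_x$ is reductive. We denote by $V_x=T_xX/\fg x$ its \emph{slice representation}, and use the coefficients $E|_{G_x}$ for it. Luna's slice theorem \cite{Lu} provides a smooth affine $\bG$-variety $\bX'$ with a real point $x'$, and strongly \'etale morphisms
\[
\bX\longleftarrow\bX'\longrightarrow\bG\times_{\bG_x}V_x
\]
sending $x'$ to $x$ and to $[1,0]$. They can be chosen over $\RR$, see \cite[Appendix A]{AG09}.

The variety on the right is the normal bundle of $\bG x$. The real points of $\bG x$ form finitely many $G$-orbits $Gx_j$, which are open and closed. So the real points of the normal bundle form the disjoint union of the manifolds $G\times_{G_{x_j}}V_{x_j}$. In particular, $y=\pi(x)$ has a neighborhood $\Omega$ with
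\begin{equation}\label{eq:slice}
X_\Omega\simeq\bigsqcup_jG\times_{G_{x_j}}U_j ,
\end{equation}
where $U_j\subseteq V_{x_j}$ is an invariant open neighborhood of the null cone, and the fiber over $y$ corresponds to the null cones.

\begin{prop}\label{prop:slice}
\leavevmode
\begin{enumerate}
\item Let $y\in\pi(X)$. If $V_x$ is $N$-localizable for every real point $x$ of the closed orbit over $y$, then $X$ is $N$-localizable at $y$.
\item Up to $G$-conjugacy and isomorphism, there are only finitely many pairs $(\bG_x,V_x)$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), the ring of invariants of the normal bundle is identified by restriction with the ring of invariants of each $V_{x_j}$. By \eqref{eq:shapiro}, the normal bundle is therefore $N$-localizable. It remains to apply Lemma \ref{lem:etale} twice.

For (2), the stabilizers of closed orbits form finitely many $\bG(\CC)$-conjugacy classes \cite{Lu}. The conjugates of $\bG_x$ defined over $\RR$ are the real points of $\bG/N_{\bG}(\bG_x)$, so they form finitely many $G$-orbits. For a fixed reductive subgroup $\bH$, the $\bH$-module $T_xX$ is locally constant on the real points of $\bX^{\bH}$, which have finitely many connected components.
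\end{proof}

\section{Elliptic Theory for Equivariant Distributions}\label{sec:ell}

Throughout this section, $X=W$ is a non-zero representation of $\bG$. Our goal is to show that smooth cohomology classes are dense in $I(W)$.

\subsection{The Dual Complex}

Choose orthonormal coordinates $x_j$ on $W$, put $\xi_j=-i\partial_j$, and write $z=(x,\xi)$. Let $\cW$ be the Weyl algebra generated by these operators, and let $\cW_k$ be the subspace of elements of total degree at most $k$. Put
\[
\sH:=|x|^2+|\xi|^2,\qquad \Lambda:=(\sH+t^2)^{1/2},
\]
where $t\ge1$ is a parameter. The spaces $\Lambda^sL^2(W)$ do not depend on $t$. They increase with $s$, and their union is $\Sc^*(W)$.

We identify the dual of $\Sc(W)\otimes E$ with $\Sc^*(W)\otimes F$, where $F=E^*\otimes|{\det}_W|^{-1/2}$ and the action on the first factor is normalized to be unitary on $L^2(W)$. Then $Z\in\fg$ acts by
\[
\tau(Z)=\omega(Z)+\sigma(Z),\qquad \omega(Z)=-\sum_j(Zx)_j\partial_j-\tfrac12\tr_W Z,
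\]
where $\omega(Z)$ is skew-symmetric and $\sigma(Z)\in\End F$.

Let $Z_1,\dots,Z_\ell$ be an orthonormal basis of $\fp$ for a $K$-invariant inner product. Let $\ve_i$ and $\iota_i$ be the corresponding operators of exterior and interior multiplication on $\bigwedge^\bullet\fp^*$. The dual of the complex computing $H_\bullet(W)$ is
\[
\cC=\bigl({\textstyle\bigwedge^\bullet}\fp^*\otimes\Sc^*(W)\otimes F\bigr)^K,\qquad d=\sum_i\ve_i\,\tau(Z_i).
\]
We denote its cohomology by $\cH$. A class $\alpha\in\cH$ defines a functional $f\mapsto\alpha(f)$ on cycles, and the resulting map $\cH\to I(W)$ is onto by the Hahn--Banach theorem.

Let $\cC_s\subset\cC$ be the space of cochains with coefficients in $\Lambda^sL^2(W)$, and let $\cH_s\subseteq\cH$ be the space of classes that have a representative in $\cC_s$. After choosing a $K$-invariant inner product on $F$, we regard $\cC_0$ as a Hilbert space with norm $\|\cdot\|$. Finally, set
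\[
\cD:=\cW\otimes\End F,\qquad A:=\cD^{\bG},\qquad A_k:=A\cap(\cW_k\otimes\End F).
\]
The algebra $A$ acts on the complex $\cC$, and $A_k\cH_s\subseteq\cH_{s+k}$.

\subsection{Symbols}

We need only a very coarse symbol calculus. Consider the $C^*$-algebra of bounded families $(T_t)_{t\ge1}$ of operators on $L^2(W)$. We write $o(1)$ for a bounded family whose norm tends to $0$ as $t\to\infty$, and denote by $\mathfrak Q$ the quotient by the ideal of such families.

\begin{lem}\label{lem:symbol}
Let $s\in\RR$.
\begin{enumerate}
\item The classes $\hat z_j\in\mathfrak Q$ of $z_j\Lambda^{-1}$ are self-adjoint and commute, and $1-\sum\hat z_j^2$ is the class of $t^2\Lambda^{-2}$. In particular, their joint spectrum lies in the closed unit ball.
\item If $a\in\cW_k$ has symbol $a_k$ in degree $k$, then $\Lambda^{-s-k}a\Lambda^s$ is a bounded family with class $a_k(\hat z)$.
\item If $a\in\cW_2$, then $\Lambda^{-s}a\Lambda^s=a+\frac s2[a,\sH]\Lambda^{-2}+o(1)$.
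\end{enumerate}
\end{lem}

\begin{proof}
The space $\cW_k$ is spanned by monomials $a$ of length at most $k$ in the creation and annihilation operators. Such a monomial satisfies $[\sH,a]=\nu a$ for an integer $\nu$. It maps the $\mu$-eigenspace of $\sH$ to the $(\mu+\nu)$-eigenspace, with norm $O(\mu^{k/2})$. On the $\mu$-eigenspace, if $a$ does not vanish there, we have
\[
\Lambda^{-s}a\Lambda^s=a\Bigl(1+\frac{\nu}{\mu+t^2}\Bigr)^{-s/2}
=a\Bigl(1-\frac{s\nu}{2(\mu+t^2)}+O\bigl((\mu+t^2)^{-2}\bigr)\Bigr).
\]
This gives (3). It also shows that $\Lambda^{-s-k}a\Lambda^s$ is a bounded family, that its class does not depend on $s$, and that the class vanishes for $a\in\cW_{k-1}$. Hence the class depends only on $a_k$, and is compatible with products and adjoints. This gives (1) and (2).
\end{proof}

In particular, if a family $T$ has class $\Phi(\hat z)$, where $\Phi$ is a real polynomial with $\Phi\ge\gamma$ on the unit ball, then $\re T\ge\gamma-1$ for all large $t$.

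\subsection{The Basic Estimate}

Write $\omega_i=\omega(Z_i)$ and $\sigma_i=\sigma(Z_i)$. Since $Z_i$ is symmetric on $W$, a direct computation gives
\[
[\omega_i,\sH]=2\beta_i,\qquad \beta_i(x,\xi):=\langle Z_i\xi,\xi\rangle-\langle Z_ix,x\rangle.
\]
The common zero set of the polynomials $\beta_i$ is $\cM(W\oplus W^*)$. By Theorem \ref{thm:KN}, there is an invariant polynomial $P\ge0$ on $W\oplus W^*$, homogeneous of some degree $2m>0$, such that
\begin{equation}\label{eq:P}
P(z)>0\quad\text{whenever } z\neq0\text{ and }\beta_1(z)=\dots=\beta_\ell(z)=0.
\end{equation}
Namely, we take a sum of even powers of homogeneous generators of the invariants, or $P=0$ if all the invariants are constant. Let $\hat P\in\cW_{2m}$ be the symmetrization of $P$. It is invariant, and we put
\[
Q:=\hat P+t^{2m}.
\]
The next theorem says that the cone of $Q$ is acyclic on all sufficiently large Sobolev spaces.

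\begin{thm}\label{thm:cone}
There are an integer $s_0\ge0$ and a constant $C$ such that, for every $s\ge s_0$, the following holds for all $t$ larger than some $t_s$. If $u\in\cC_s$ and $v\in\cC_{s+2m}$ satisfy $du=0$ and $Qu=dv$, then there are $u'\in\cC_s$ and $v'\in\cC_{s+2m}$ with
\[
u=du',\qquad v=Qu'-dv',\qquad
\|\Lambda^{-s}u'\|\le C\bigl(\|\Lambda^{-s}u\|+\|\Lambda^{-s-2m}v\|\bigr).
\]
\end{thm}

\begin{proof}
Put $d_s=\Lambda^{-s}d\Lambda^s$ and $Q_s=\Lambda^{-s-2m}Q\Lambda^s$, and consider the operator
\[
\delta(u,v)=(d_su,\;Q_su-d_{s+2m}v)
\]
on $\cC\oplus\cC$. It satisfies $\delta^2=0$. We regard it as a closed operator on the Hilbert space $\cC_0\oplus\cC_0$, with its maximal domain. We have to show that every $w\in\ker\delta$ is of the form $\delta w'$ with $\|w'\|\le C\|w\|$.

\emph{Step 1: a homotopy.} Let $B_i=\Lambda^{-1}\beta_i\Lambda^{-1}$. These are bounded self-adjoint families with classes $\beta_i(\hat z)$. By Lemma \ref{lem:symbol},
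\begin{equation}\label{eq:ds}
d_s=\sum_i\ve_i(\omega_i+\sigma_i+sB_i)+o(1),
\end{equation}
and $Q_s$ is a bounded family with class $q(\hat z)$, where
\[
q(z)=P(z)+(1-|z|^2)^m.
\]
The commutators $[\omega_i,B_j]$ are bounded families too, because
\[
[\omega_i,B_j]=(\omega_i-\Lambda^{-1}\omega_i\Lambda)B_j+\Lambda^{-1}[\omega_i,\beta_j]\Lambda^{-1}+B_j(\Lambda\omega_i\Lambda^{-1}-\omega_i).
\]

The operator $h=\sum_i\iota_iB_i$ commutes with $K$. Writing $\{\cdot,\cdot\}$ for the anticommutator, we get from \eqref{eq:ds} and $[B_i,B_j]=o(1)$ that
\[
\{d_s,h\}=s\sum_iB_i^2+\sum_iB_i(\omega_i+\sigma_i)+\sum_{i,j}\ve_i\iota_j[\omega_i,B_j]+o(1).
\]
The only unbounded terms are the $B_i\omega_i$, and their symmetric parts $\frac12[B_i,\omega_i]$ are bounded. Hence there is a constant $c_0\ge0$, \emph{independent of $s$ and $t$}, such that on Schwartz cochains
\begin{equation}\label{eq:dh}
\re\{d_s,h\}\ge s\sum_iB_i^2-c_0+o(1).
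\end{equation}

For a constant $c>0$, to be chosen below, define $\kappa(u,v)=(hu+cv,-hv)$. Then
\[
\{\delta,\kappa\}=
\begin{pmatrix}
\{d_s,h\}+cQ_s & c\,(d_s-d_{s+2m})\\[2pt]
[Q_s,h] & \{d_{s+2m},h\}+cQ_s
\end{pmatrix}.
\]
The lower left entry is $o(1)$. The upper right entry is $-2mc\sum_i\ve_iB_i+o(1)$, and
\[
2mc\sum_i\|B_iv\|\,\|u\|\le\ell m^2c^2\sum_i\|B_iv\|^2+\|u\|^2.
\]
Together with \eqref{eq:dh}, this gives
\begin{equation}\label{eq:pos}
\re\{\delta,\kappa\}\ge(s-\ell m^2c^2)\sum_iB_i^2+c\re Q_s-c_0-1+o(1).
\end{equation}

\emph{Step 2: positivity.} On the closed unit ball we have $q\ge0$, and by \eqref{eq:P} we have $q>0$ at the common zeros of the $\beta_i$. Choose $c$ so that $cq>c_0+3$ at these zeros. Then $\sum\beta_i^2$ is bounded away from $0$ on the compact part of the ball where $cq\le c_0+3$. Hence there is an integer $s_0\ge \ell m^2c^2$ such that
\[
(s-\ell m^2c^2)\sum_i\beta_i^2+cq\ge c_0+3
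\]
on the whole ball, for all $s\ge s_0$. Fix such an $s$. By \eqref{eq:pos} and Lemma \ref{lem:symbol}, we have $\re\{\delta,\kappa\}\ge\frac12$ for all large $t$. The norm of $\kappa$ is bounded independently of $s$ and $t$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:basic}
\|w\|\le C\bigl(\|\delta w\|+\|\delta^*w\|\bigr)
\end{equation}
for all $w\in\cC_0\oplus\cC_0$ with Schwartz coefficients.

\emph{Step 3: solving the equation.} We first extend \eqref{eq:basic} to all $w$ in the domains of both $\delta$ and its Hilbert space adjoint. The operators $J_\epsilon=e^{-\epsilon\sH}$ commute with $K$, map $L^2(W)$ to $\Sc(W)$, and tend strongly to $1$ as $\epsilon\to0$. If $a\in\cW_2$ and $[\sH,a]=\nu a$, then $[a,J_\epsilon]=(1-e^{-\epsilon\nu})aJ_\epsilon$. This is bounded uniformly in $\epsilon\le1$, and tends strongly to $0$. Up to bounded operators, $\delta$ and its formal adjoint are combinations of the $\omega_i$ with constant coefficients. Hence $\delta J_\epsilon w\to\delta w$ and $\delta^*J_\epsilon w\to\delta^*w$, which gives the extension.

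Now let $w\in\ker\delta$. Let $g$ lie in the domain of $\delta^*$, and let $g_1$ be its orthogonal projection to $\ker\delta$. Then $g-g_1$ is orthogonal to the image of $\delta$, so $\delta^*g_1=\delta^*g$. Applying \eqref{eq:basic} to $g_1$, we obtain
\[
|(w,g)|=|(w,g_1)|\le C\|w\|\,\|\delta^*g\|.
\]
By the Riesz representation theorem, there is $w'$ with $\|w'\|\le C\|w\|$ and $(w,g)=(w',\delta^*g)$ for all such $g$. That is, $\delta w'=w$.
\end{proof}

\subsection{Smooth Classes}

We fix $s_0$ as in Theorem \ref{thm:cone}. The theorem implies that $\hat P$ has elliptic regularity on cohomology, down to the level $s_0$.

\begin{lem}\label{lem:reg}
Let $s\ge s_0$, $n\ge0$ and $\alpha\in\cH$. If $\hat P^j\alpha\in\cH_{s+2mn}$ for $0\le j\le n$, then $\alpha\in\cH_s$.
\end{lem}

\begin{proof}
By induction, it suffices to treat $n=1$. Choose cocycles $u,v\in\cC_{s+2m}$ representing $\alpha$ and $\hat P\alpha$. Then $\hat Pu=v+dw$, where $w\in\cC_{s'+2m}$ for some $s'\ge s+2m$. Take $t>\max(t_s,t_{s'})$. Theorem \ref{thm:cone}, applied at the level $s$ to the pair $(0,v+t^{2m}u)$, gives a cocycle $u'\in\cC_s$ and a cochain $w'\in\cC_{s+2m}$ with
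\[
Qu'=v+t^{2m}u+dw'.
\]
Thus $Q(u-u')=d(w-w')$. By Theorem \ref{thm:cone} at the level $s'$, the cocycle $u-u'$ is a coboundary.
\end{proof}

\begin{defn}
A class $\alpha\in\cH$ is \emph{$k$-smooth} if $A_k\alpha\subseteq\cH_{s_0}$.
\end{defn}

\begin{lem}\label{lem:smooth}
If $\hat P^j\alpha\in\cH_{s_0}$ for $0\le j\le n$, then $\alpha$ is $2n$-smooth.
\end{lem}

\begin{proof}
Let $a\in A_{2n}$. Since $\hat P$ has scalar coefficients, $(\ad\hat P)^i(a)\in A_{2n+i(2m-2)}$. So for $j\le n$,
\[
\hat P^ja\alpha=\sum_{i=0}^j\binom ji(\ad\hat P)^i(a)\,\hat P^{j-i}\alpha\ \in\ \cH_{s_0+2mn}.
\]
By Lemma \ref{lem:reg}, we get $a\alpha\in\cH_{s_0}$.
\end{proof}

We are ready to prove the main result of this section.

\begin{thm}\label{thm:smooth}
For every $k$, the $k$-smooth classes have dense image in $I(W)$.
\end{thm}

\begin{proof}
For $s\ge s_0$, let $D(n,s)$ be the space of classes $\alpha$ with $\hat P^j\alpha\in\cH_s$ for $0\le j\le n$. Every class lies in some $D(0,s)$. By Lemmas \ref{lem:reg} and \ref{lem:smooth}, for fixed $s$ and large $n$ the space $D(n,s)$ consists of $k$-smooth classes. It therefore suffices to approximate every $\alpha\in D(n,s)$ by elements of $D(n+1,s)$.

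Let $v\in\cC_s$ represent $\alpha$. For large $t$, Theorem \ref{thm:cone} applied to $(0,t^{2m}v)$ gives a cocycle $u_t\in\cC_s$ whose class $\alpha_t$ satisfies
\begin{equation}\label{eq:res}
(\hat P+t^{2m})\alpha_t=t^{2m}\alpha.
\end{equation}
Since $\hat P^{j+1}\alpha_t=t^{2m}\hat P^j(\alpha-\alpha_t)$, induction on $j$ shows that $\alpha_t\in D(n+1,s)$. Moreover,
\[
\|\Lambda^{-s}u_t\|\le Ct^{2m}\|\Lambda^{-s-2m}v\|\le C\|\Lambda^{-s}v\|,
\]
which is bounded in $t$. For a Schwartz function $f$ we have $\|\Lambda^sf\|=O(t^s)$. Hence $\alpha_t(f)=O(t^s)$ for every cycle $f$. The transpose of $\hat P$ preserves cycles, so also $(\hat P^J\alpha_t)(f)=O(t^s)$ for every $J$. Iterating \eqref{eq:res} gives
\[
\alpha_t=\sum_{j=0}^{J-1}(-t^{-2m}\hat P)^j\alpha+(-t^{-2m}\hat P)^J\alpha_t.
\]
Choosing $J$ with $2mJ>s$, we conclude that $\alpha_t(f)\to\alpha(f)$ as $t\to\infty$.
\end{proof}

\section{Analytic Continuation}\label{sec:cont}

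We keep the notation of Section \ref{sec:ell}, and assume in addition that $G$ is Zariski dense in $\bG$ and that $W$ has non-constant invariants. The first assumption guarantees that $\tau\colon\fg\to\cD$ is $\bG$-equivariant after complexification. Let $p_1,\dots,p_r$ be homogeneous generators of $\RR[W]^{\bG}$ of positive degree. We use them to embed $Y$ in $\RR^r$, and we put
\[
\rho:=p_1^2+\dots+p_r^2.
\]

\subsection{A Two-Sided Functional Equation}

Let $\Bbbk=\CC(\lambda)$. Let $\cB$ be the space of formal differential operators with coefficients in $\Bbbk[W][\rho^{-1}]\rho^\lambda\otimes\End F$. It is a $\cD$-bimodule. It carries a rational action of $\bG(\CC)$ which fixes $\rho^\lambda$, and the differential of this action is $Z\mapsto[\tau(Z),\cdot\,]$. Let $(e_j)$ be a basis of $\fg$.

\begin{prop}\label{prop:fe}
For every integer $M\ge1$, there are finitely many $a_\nu,a'_\nu\in A$ and $c_\nu\in\Bbbk$, and an invariant element $\sum_je_j\otimes\eta_j\in\fg\otimes\cB$, such that
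\begin{equation}\label{eq:fe}
\rho^\lambda=\sum_\nu c_\nu(\lambda)\,a_\nu\,\rho^{\lambda+M}a'_\nu+\sum_j\tau(e_j)\eta_j .
\end{equation}
\end{prop}

\begin{proof}
We use the following facts on algebraic $D$-modules over a field of characteristic zero \cite{Be72,HTT}: the module $\Bbbk[W][\rho^{-1}]\rho^\lambda$ is holonomic, external products and direct images preserve holonomicity, and holonomic modules have finite length.

View $\cW$-bimodules as $D$-modules on $W\times W$. Then $\cB=\cB_0\otimes\End F$, where $\cB_0$ is the direct image of $\Bbbk[W][\rho^{-1}]\rho^\lambda$ under the diagonal embedding. So $\cB_0$ is holonomic.

We now average $\cB$ over the group. Let $\cL=\CC[\bG]\otimes\cB$ be the space of regular maps $l\colon\bG(\CC)\to\cB$. For $a\in\cD$ and $Z\in\fg$, define
\begin{gather*}
(al)(g)=(g^{-1}\cdot a)\,l(g),\qquad (la)(g)=l(g)\,a,\\
(\nabla_Zl)(g)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}l(ge^{\epsilon Z})+\tau(Z)\,l(g).
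\end{gather*}
The first two operations make $\cL$ a $\cD$-bimodule, and they commute with $\nabla$. Together with multiplication by $\CC[\bG]$, these operations make $\cL$ a $D$-module on $\bG\times W\times W$. It is obtained from the external product of $\cB_0$ and a flat vector bundle on $\bG$ with fiber $\End F$ by the change of variables $(g,x,x')\mapsto(g,gx,x')$. Hence it is holonomic. The quotient
\[
\cK:=\cL/\nabla_{\fg}\cL
\]
is the zeroth direct image of $\cL$ on $W\times W$, computed with an invariant volume form on $\bG$. So $\cK$ is holonomic, and in particular it has finite length as a bimodule over $\Bbbk\otimes\cD$.

The group $\bG(\CC)\times\bG(\CC)$ acts rationally on $\cL$ by
\[
((h_1,h_2)l)(g)=h_2\cdot l(h_1^{-1}gh_2).
\]
This action sends $ala'$ to $(h_1\cdot a)\bigl((h_1,h_2)l\bigr)(h_2\cdot a')$, and it conjugates $\nabla_Z$ to $\nabla_{\Ad(h_2)Z}$. Hence it descends to $\cK$. The invariants of the first factor in $\cL$ are the constant maps, on which $\nabla_Z$ acts as $\tau(Z)$. Since taking invariants is exact, we obtain
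\begin{equation}\label{eq:inv}
\cK^{\bG\times\bG}=\cB^{\bG}\Big/\Bigl\{\sum_j\tau(e_j)\eta_j:\ \sum_je_j\otimes\eta_j\in(\fg\otimes\cB)^{\bG}\Bigr\}.
\end{equation}

Let $\gamma_n\in\cK^{\bG\times\bG}$ be the class of the constant map $\rho^{\lambda+nM}$. The sub-bimodules generated by the $\gamma_n$ form a descending chain, which must stabilize. Thus $\gamma_n=R\gamma_{n+1}$ for some $n$ and some $R\in\Bbbk\otimes\cD\otimes\cD^{\mathrm{op}}$. Both classes are invariant, so we may replace $R$ by its projection to the invariants $\Bbbk\otimes A\otimes A^{\mathrm{op}}$. By \eqref{eq:inv}, this is the identity \eqref{eq:fe} with $\lambda+nM$ in place of $\lambda$. It remains to shift $\lambda$.
\end{proof}

The last term of \eqref{eq:fe} acts trivially on cohomology, by the following computation. We regard $\cC$ as the subcomplex of relative cochains in the Chevalley--Eilenberg complex of $\fg$.

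\begin{lem}\label{lem:homotopy}
Let $\sum_je_j\otimes\eta_j\in(\fg\otimes\cB)^{\bG}$ and put $\eta=\sum_j\iota(e_j)\eta_j$. Then $\eta$ preserves relative cochains, and we have an identity of formal differential operators
\[
d\eta+\eta d=\sum_j\tau(e_j)\eta_j.
\]
\end{lem}

\begin{proof}
The operator $\eta$ commutes with $K$ and anticommutes with $\iota(\fk)$, which gives the first claim. Let $\ve^k$ denote exterior multiplication by the dual basis of $(e_k)$. Cartan's formula reads
\[
\{d,\iota(e_j)\}=\tau(e_j)+\sum_k\ve^k\iota([e_k,e_j]),
\]
and $[d,\eta_j]=\sum_k\ve^k[\tau(e_k),\eta_j]$. By invariance, $\sum_je_j\otimes[\tau(e_k),\eta_j]=-\sum_j[e_k,e_j]\otimes\eta_j$. Therefore
\[
\{d,\eta\}=\sum_j\bigl(\{d,\iota(e_j)\}\eta_j-\iota(e_j)[d,\eta_j]\bigr)
=\sum_j\tau(e_j)\eta_j+\sum_{j,k}\{\ve^k,\iota([e_k,e_j])\}\,\eta_j.
\]
The last sum is $-\sum_j\tr(\ad e_j)\eta_j$, which vanishes since $\fg$ is reductive.
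\end{proof}

\subsection{Crossing the Null Cone}

Let $s\ge0$ be an integer. The space $\Lambda^sL^2(W)$ is dual to the space of functions $f$ with $\cW_sf\subset L^2(W)$. Hence its elements can be multiplied by any $C^s$ function whose derivatives up to order $s$ are polynomially bounded, and the result is a tempered distribution. For a multi-index $\mu$, the function $y^\mu|y|^{2\lambda}$ on $\RR^r$ is of this kind when $|\mu|+2\re\lambda>s$. Consequently,
\begin{equation}\label{eq:holo}
\text{for }u\in\cC_s,\text{ the family }(p^\mu\rho^\lambda)u\in\cC\text{ is holomorphic on }\{|\mu|+2\re\lambda>s\}.
\end{equation}
Similarly, the coefficients of an element of $\cB$ become as differentiable as we wish when $\re\lambda$ is large. So the formal identities above can be applied to any given cochain for $\re\lambda\gg0$.

\begin{prop}\label{prop:null}
Let $f$ be a cycle for $W$ with the following properties:
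\begin{enumerate}
\item it is annihilated by $\varphi I(W)$ for every cutoff $\varphi$ on $Y\setminus\{0\}$;
\item it is annihilated by every $u\in I(W)$ such that $\fm_0^{s_0+1}u=0$.
\end{enumerate}
Then $f$ is annihilated by $I(W)$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:fe} with $M=s_0+1$, and choose $k\ge0$ such that all the $a'_\nu$ lie in $A_k$. By Theorem \ref{thm:smooth}, it suffices to show that $\alpha(f)=0$ for a $k$-smooth class $\alpha$. Choose cocycles $u,u_\nu\in\cC_{s_0}$ representing $\alpha$ and $a'_\nu\alpha$, and put
\[
U(\lambda):=\sum_\nu c_\nu(\lambda)\,a_\nu\bigl(\rho^{\lambda+M}u_\nu\bigr).
\]
By \eqref{eq:holo}, this family is meromorphic on the half-plane $\re\lambda>-\frac12$. For $\re\lambda\gg0$ it is a cocycle, and by \eqref{eq:fe} and Lemma \ref{lem:homotopy} it is cohomologous to $\rho^\lambda u$. In particular, the constant term $u^0$ of its Laurent expansion at $\lambda=0$ is a cocycle.

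We first show that $u^0(f)=0$. Let $\psi$ be a smooth function on $\RR$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The functions
\[
\varphi_n=\psi(n\rho)\bigl(1-\psi(\rho/n)\bigr)\rho^\lambda
\]
are cutoffs on $Y\setminus\{0\}$. For $\re\lambda>s_0$ they converge to $\rho^\lambda$ locally in $C^{s_0}(W)$, with uniform polynomial bounds. By (1), we get $U(\lambda)(f)=(\rho^\lambda u)(f)=0$ for $\re\lambda\gg0$. Hence $U(\lambda)(f)$ vanishes identically, and $u^0(f)=0$.

Next, let $|\mu|=s_0+1$ and let $f'$ be any cycle. The identity
\[
\bigl(p^\mu U(\lambda)\bigr)(f')=\bigl((p^\mu\rho^\lambda)u\bigr)(f')
\]
holds for $\re\lambda\gg0$. By \eqref{eq:holo}, its right-hand side is holomorphic on $\re\lambda>-\frac12$, with value $(p^\mu u)(f')$ at $\lambda=0$. Comparing constant terms, we see that $\fm_0^{s_0+1}$ annihilates the image of $u-u^0$ in $I(W)$. By (2), we conclude that $\alpha(f)=u(f)=u^0(f)=0$.
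\end{proof}

\section{The Localization Principle}

We now combine the previous sections to prove the results stated in the introduction.

\subsection{Proof of Theorem \ref{A}}

We argue by induction on the dimension of $\bG$, and then on its number of components. So we assume the theorem for all proper reductive subgroups of $\bG$, for all varieties and coefficients.

The Zariski closure of $G$ is a reductive subgroup with the same real points, and its ring of invariants contains $\RR[\bY]$. Hence the theorem for this subgroup implies the theorem for $\bG$, and we may assume that $G$ is Zariski dense.

First, let $X=W$ be a representation with $W^{\bG}=0$. If all the invariants are constant, then $\fm_0=0$ and there is nothing to prove. Otherwise, note that the points of a closed orbit over $y\neq0$ are non-zero, so their stabilizers are proper subgroups. By the inductive hypothesis and Proposition \ref{prop:slice}, there is a single integer $N$ such that $W$ is $N$-localizable at every non-zero point of $\pi(W)$. We may take $N\ge s_0+1$. By Lemma \ref{lem:local}, a cycle annihilated by $I_N(W)$ satisfies the first assumption of Proposition \ref{prop:null}, and it satisfies the second by the choice of $N$. So it is annihilated by $I(W)$, and $W$ is $N$-localizable.

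By Lemma \ref{lem:trivial}, the theorem now holds for every representation of $\bG$. Together with the inductive hypothesis, this covers all the slice representations of an arbitrary smooth affine $\bG$-variety $\bX$. By Proposition \ref{prop:slice} and Lemma \ref{lem:local}, $X$ is $N$-localizable for some $N$. \qed

\begin{example}\label{ex:N}
The exponent in Theorem \ref{A} cannot be omitted. Let $G=\mathrm{GL}_3(\RR)$ act on the pairs $(v,v')\in\RR^3\oplus(\RR^3)^*$. The invariants are generated by $q=\sum v_iv_i'$. Let $E$ be the span of the three distributions $\partial_i\delta(v)\,dv\,dv'$. It is a twist of the standard representation by a non-trivial power of $|\det|$, and evaluation gives an invariant functional $u$ on $\Sc(X)\otimes E$. We have $qu\neq0$, since $q\,\partial_i\delta(v)=-v_i'\,\delta(v)$.

On the other hand, the set $\{q\ne0\}$ is $G/\mathrm{GL}_2(\RR)\times\RR^\times$, and $E^*$ has no $\mathrm{GL}_2(\RR)$-invariants. So all equivariant distributions are supported on $\{q=0\}$. Those annihilated by a maximal ideal $\fm_y$ are therefore annihilated by $q$, and $u$ does not lie in their closed span.
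\end{example}

\subsection{Equivariant Distributions}

To treat distributions that are not tempered, we need the following variant of a result in \cite[Appendix B]{AG09}.

\begin{lem}\label{lem:temp}
If $u$ is an equivariant distribution on $X$ and $\varphi$ is a cutoff on $Y$, then $\varphi u$ is tempered.
\end{lem}

\begin{proof}
Embed $\bX$ as a closed invariant subvariety of a representation. Let $\|g\|$ be the sum of the norms of $g$ and $g^{-1}$ in a faithful representation of $\bG$. We measure derivatives on $X$ using a finite-dimensional $G$-stable space of algebraic vector fields which spans the tangent bundle.

Let $S\subseteq X$ be the preimage of a closed ball containing $\supp\varphi$. By Section \ref{ss:min}, there is a bounded open semi-algebraic set $B\subseteq X$ which meets every orbit in $S$. The function $x\mapsto\inf\{\|g\|:x\in gB\}$ is semi-algebraic and locally bounded on the closed set $S$, so it is polynomially bounded there.

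Choose a non-negative $\theta\in C_c^\infty(X)$ equal to $1$ near $\overline B$, and let $j$ be the order of $u$ near $\supp\theta$. By equivariance, $u$ has order at most $j$ near $S$. For large $n$, the function
\[
\Theta:=\int_G\|g\|^{-n}\,g\theta\,dg
\]
has bounded continuous derivatives up to order $j$. By the previous paragraph, $1/\Theta$ is polynomially bounded on $S$. For $f\in C_c^\infty(X)\otimes E$, equivariance gives
\[
u(\varphi f)=\int_G\|g\|^{-n}\,u\bigl(\theta\cdot g^{-1}(\varphi f/\Theta)\bigr)\,dg.
\]
The integrand is at most $C\|g\|^{n_0-n}\|\varphi f/\Theta\|_{C^j}$, with $n_0$ independent of $n$. So for large $n$, the integral is bounded by a Schwartz seminorm of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By Theorem \ref{A} in degree $0$, the equivariant tempered distributions supported on fibers of $\pi$ span a dense subspace of the equivariant tempered distributions. Let $u$ be supported on the fiber over $y$. Using \eqref{eq:slice} and a cutoff equal to $1$ near $y$, we write $u$ as a finite sum of equivariant tempered distributions $u_j$, where $u_j$ is supported on the part of the fiber lying in $G\times_{G_{x_j}}U_j$. By Section \ref{ss:min}, the closure of every orbit in this part contains $x_j$. Hence $u_j$ is supported on the fiber of $\phi$ through $x_j$. This proves the first claim.

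Every equivariant distribution $u$ is the limit of its cutoffs $\varphi u$, and these are tempered by Lemma \ref{lem:temp}. So the second claim follows from the first.
\end{proof}

\subsection{Orbital Integrals}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\cO\subseteq H_0(X)^*$ be the closed span of the regular orbital integrals. We first observe that $\cO$ contains every $u\in H_0(X)^*$ supported on the fiber over a point $y$ with $\Delta(y)\ne0$. Indeed, in this case \eqref{eq:slice} takes the form $\bigsqcup_jG/G_{x_j}\times U_j$, and the fiber is $\bigsqcup_j G/G_{x_j}\times\{0\}$. By \eqref{eq:shapiro} in degree $0$, the $j$-th part of $u$ vanishes unless $\chi$ is trivial on $G_{x_j}$, in which case it corresponds to a distribution on $U_j$ supported at $0$. So $u$ is a finite sum of transversal derivatives of regular orbital integrals, and these are limits of difference quotients.

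For (1), each regular orbital integral is an eigenvector of $\Delta$ with non-zero eigenvalue, so it lies in $\Delta^NH_0(X)^*$. Conversely, let $u$ be annihilated by $\fm_y^N$. If $\Delta(y)=0$ then $\Delta^Nu=0$, and otherwise $\Delta^Nu\in\cO$ by the observation above. Theorem \ref{A} now gives $\Delta^NH_0(X)^*\subseteq\cO$.

For (2), the algebra $\cA_\chi$ acts on $H_0(X)^*$ by transposition. Differential operators do not increase supports, so the observation shows that $\cO$ is a submodule. By (1), the annihilator of $H_0(X)^*/\cO$ is a two-sided ideal of $\cA_\chi$ containing $\Delta^N$. This element of $\cA_\chi$ is non-zero, as it does not annihilate a regular orbital integral. If $\cA_\chi$ is simple, it follows that $\cO=H_0(X)^*$.
\end{proof}

We end with a family of actions to which the criterion applies.

\begin{example}\label{ex:gl}
Let $n,k\ge1$, let $G=\mathrm{GL}_n(\RR)$ act by conjugation on $X=\mathfrak{gl}_{n+k}(\RR)$, and let $\chi$ be a unitary character. Write $d\chi=\zeta\cdot\tr$ with $\zeta\in i\RR$. Up to a trivial summand, a point of $X$ consists of an $n\times n$ matrix $a$, column vectors $b_1,\dots,b_k$ and row vectors $c_1,\dots,c_k$. The invariant
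\[
\Delta=\det\bigl(c_1a^{i+j}b_1\bigr)_{0\le i,j<n}
\]
is a discriminant, since the action is free on $\{\Delta\ne0\}$.

The Fourier transform in the $b_i$ identifies $\cA_\chi$ with the tensor product of a Weyl algebra and the quantized Gieseker algebra $\bar\cA_\lambda(n,2k)$ of \cite{Lo2}, which is the quantum Hamiltonian reduction of $\mathfrak{sl}_n\oplus\mathrm{Hom}(\CC^n,\CC^{2k})$. Here $\lambda=-k-\zeta$, because the Fourier transform preserves the symmetrized comoment map, and this map corresponds to $\lambda=-k$. By \cite[Theorems 1.1 and 1.3]{Lo2}, the algebra $\bar\cA_\lambda(n,r)$ is simple if $\lambda\notin\mathbb Q$, and also if $\lambda$ is an integer with $-r<\lambda<0$. Hence $\cA_\chi$ is simple, and the regular orbital integrals span a dense subspace of the equivariant tempered distributions.

For the trivial character, the algebra $\cA_\chi$ does not depend on the real form. So the same conclusion holds for $\mathrm U(p,q)$ acting on $\mathfrak u(p+p',q+q')$, whenever $p'+q'\ge1$.
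\end{example}

\end{document}
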